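\documentclass[nofootinbib]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem*{theorem}{Theorem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Simplicial Tensor Models Are Melonic at Every Imaginary Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the melonic large $N$ limit of tensor models with simplicial interaction holds for the integrals themselves, beyond formal power series. The result covers the colored $O(N)$ and $U(N)$ models of every rank $D\geq 3$ with an imaginary coupling constant, for which the partition function is finite and positive. The coupling is arbitrary, and may lie far outside the disk of convergence of the melonic series. We first obtain a dimension-free estimate for Gaussian integrals with a general deterministic multilinear interaction. We then apply it to tensor models, to tensor field theories, to a tensor quantum mechanics with a positive potential at every temperature, and to the colored Boulatov and Ooguri models over finite groups. Finally, we compute the lower-tail large deviations of the prism invariant of Gaussian tensors. No graph expansion is used.
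\end{abstract}

\maketitle

\noindent\emph{MSC(2020) classification:} 81T32; 81T08; 60B20; 60F10.

\section{Introduction}

Tensor models with a simplicial interaction generate sums over $D$-dimensional triangulations. The \emph{colored models} \cite{colored} were the first for which a $1/N$ expansion was found \cite{G1,G2}. Their leading order consists of melonic graphs, and is resummed by an algebraic equation \cite{BGRR}. Carrozza and Tanasa showed that a single real tensor with $O(N)^3$ symmetry and a tetrahedral interaction has the same leading order \cite{CT}. The tetrahedral vertex then became the basis of disorder-free analogues of the SYK model \cite{Witten,KT} and of melonic field theories \cite{prism,BGH}.

These results are statements about Feynman graphs, established order by order in the coupling constant. The perturbative series of these bosonic models diverge at fixed $N$, so nothing follows about the underlying integrals. Carrozza and Tanasa stress this limitation themselves, and ask that their computations be read as formal. A basic question is therefore whether the melonic solution is the large $N$ limit of an actual integral.

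Constructive methods answer this question at small coupling for quartic $U(N)$ invariant interactions \cite{Gbeyond,DGR,BDR}, a class which does not contain the tetrahedron. For the simplicial vertex much less is known. Freidel and Louapre stabilized the Boulatov model with a pillow term, and proved Borel summability at fixed cutoff \cite{FL}. Magnen, Noui, Rivasseau and Smerlak constructed its free energy, but for couplings much smaller than the natural scale of the tetrahedral vertex \cite{MNRS}. Lionni and Rivasseau treated positive interactions of higher order, in domains which shrink as $N\to\infty$ \cite{LR}. The solution of the prismatic model \cite{prism,KMT} is diagrammatic. For the SYK model, the melonic free energy was recently established at high temperature \cite{GPSZ} and then at all temperatures \cite{He}, but these proofs average over random couplings. To our knowledge, the melonic limit of a simplicial tensor integral has not been established at any non-zero coupling.

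\medskip

In this paper we establish it for the colored models, at every imaginary coupling. In rank three, let $T^0,\dots,T^3$ be independent standard Gaussian tensors of size $N$, and set
\begin{equation}\label{Z3}
Z_N(\lambda)=\E\exp\Big(\frac{i\lambda}{N^{3/2}}\sum T^0_{abc}T^1_{ade}T^2_{fbe}T^3_{fdc}\Big).
\end{equation}
This is the colored version of the tetrahedral model of \cite{CT}, with the same scaling. Integrating out $T^0$ gives an ordinary probability measure with a positive prism interaction. We prove that for \emph{every} $\lambda\in\mathbb{R}$
\begin{equation}\label{res3}
\lim_{N\to\infty}\frac{\log Z_N(\lambda)}{N^3}=2\log G+\frac32(1-G),\qquad G=1-\lambda^2G^4,\quad G>0,
\end{equation}
and that the two-point function converges to $G$. This is the leading-order equation of \cite{CT} without pillows, at $g=-\lambda^2$. Its perturbative solution converges only for $\lambda^2\leq 27/256$.

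Formula \eqref{res3} is a case of a general theorem, in which the vertex is any deterministic tensor with at least four legs. The hypothesis is that the vertex, seen as a matrix, has a bounded norm when one leg is separated from the others, and a small norm when there are at least two legs on each side. No symmetry is required, so arbitrary bounded propagators are allowed.

The proof uses the fact that each tensor is Gaussian conditionally on the others. We show that the random conditional covariances approximately solve the melonic equations, and that a convexity inequality forces every approximate solution to be close to the exact one. Several ingredients are borrowed. The removal of one field by Gaussian integration is that of \cite{prism}. Deriving Dyson equations by integration by parts is standard for random matrices \cite{HT}, and the use of a small flattening norm to discard crossing terms is inspired by \cite{BBH}. Cauchy--Schwarz bounds across cuts of a vertex appear in \cite{MNRS}. The a priori estimates use iterated Khintchine inequalities \cite{HP,BLNH}, and the convexity is that of Kempf and Ness \cite{KN}.

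\medskip

The paper is organized as follows. Section \ref{sec:model} introduces the general model, solves its melonic equations and states the theorem. Section \ref{sec:proof} contains the proof. In section \ref{sec:app} we specialize to simplicial models.

\section{General model and melonic equations}\label{sec:model}

We fix $D\geq3$, finite-dimensional Euclidean spaces $V_0,\dots,V_D$ labeled by \emph{colors}, and a tensor $J\in V_0\otimes\dots\otimes V_D$, which we also regard as a multilinear form. Let $x_c\in V_c$ be independent standard Gaussian vectors, with joint law $\gamma$. The partition function and the two-point functions are
\begin{equation}
Z(J)=\E_\gamma\, e^{iJ(x_0,\dots,x_D)},\qquad
G_c=\frac{1}{Z(J)}\,\E_\gamma\big[x_cx_c^\top e^{iJ(x_0,\dots,x_D)}\big].
\end{equation}
Other covariances can be absorbed into $J$. With $\chi=J(\,\cdot\,,x_1,\dots,x_D)\in V_0$ one has $Z(J)=\E_\gamma e^{-|\chi|^2/2}>0$.

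Throughout, $|\cdot|$ and $\la\cdot,\cdot\ra$ are the Euclidean norm and scalar product of vectors, matrices or tensors, and $\|\cdot\|$ is the operator norm. If $P$ is a non-empty proper subset of the colors of a tensor $K$, the \emph{flattening} $K^P$ is the matrix whose rows are indexed by the colors in $P$ and whose columns are indexed by the other colors. We abbreviate $K^{\{c\}}$ to $K^c$. A flattening is called \emph{middle} if it has at least two colors on each side.

\begin{definition}
Let $L\geq1$, $n\geq3$ and $1/n\leq\eps\leq1$. The tensor $J$ is \emph{$(L,\eps,n)$-admissible} if $|J|\leq L\sqrt n$, all its flattenings have norm at most $L$, and all its middle flattenings have norm at most $\eps L$.
\end{definition}

For the model \eqref{Z3} we will find $L=\max(1,|\lambda|)$, $\eps=N^{-1/2}$ and $n=N^3$. In this section and the next, $J$ is admissible and $\ell:=1+L^2$.

Given matrices $F_j$ acting on $V_j$, we define the melon and the melonic self-energies by
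\begin{equation}
\cE(F)=\Big\la J,\Big(\bigotimes_jF_j\Big)J\Big\ra,\qquad
\Phi_c(F)=J^c\Big(\bigotimes_{j\neq c}F_j\Big)(J^c)^\top .
\end{equation}
Thus $\cE(F)=\la F_c,\Phi_c(F)\ra$ for each $c$. If $0\leq F_j\leq1$ for all $j\neq c$, then $0\leq\Phi_c(F)\leq L^2$ and $|\Phi_c(F)|\leq L^2\sqrt n$. For positive definite matrices $M_c$ we set
\begin{equation}
\cS_J(M)=\frac12\sum_{c=0}^D\Tr\,(M_c-1-\log M_c)+\frac12\,\cE(M).
\end{equation}
This is the melonic truncation of the two-particle irreducible action, compare \cite{BG}. Its critical points solve the \emph{melonic equations}
\begin{equation}\label{SD}
M_c^{-1}=1+\Phi_c(M),\qquad c=0,\dots,D.
\end{equation}

\begin{lemma}\label{lem:convex}
The equations \eqref{SD} have a unique positive definite solution $G^*$. It minimizes $\cS_J$ and satisfies $\ell^{-1}\leq G^*_c\leq1$. Moreover, let $M_c$ be symmetric with $\ell^{-1}\leq M_c\leq1$, and set
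\begin{equation}\label{defW}
H_c=(G_c^*)^{-1/2}M_c(G_c^*)^{-1/2},\qquad W_c=(G_c^*)^{1/2}(H_c\log H_c)(G_c^*)^{1/2}.
\end{equation}
Then
\begin{equation}\label{stab}
\sum_c\big\la W_c,\,1+\Phi_c(M)-M_c^{-1}\big\ra\geq\ell^{-2}\sum_c|M_c-G_c^*|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\cE\geq0$ on positive matrices, $\cS_J$ has compact sublevel sets, and hence a minimizer $G^*$. Any positive definite solution of \eqref{SD} satisfies $M_c\leq1$, therefore $\Phi_c(M)\leq L^2$ and $M_c\geq\ell^{-1}$.

Let $J_*=\big(\bigotimes_c(G_c^*)^{1/2}\big)J$ and $\mathbf H=\bigotimes_cH_c$. By \eqref{SD} one has $J_*^c(J_*^c)^\top=1-G_c^*$. Since $\log\mathbf H$ is the sum of the operators $\log H_c$, each acting on its own factor, the left-hand side of \eqref{stab} equals
\[
\sum_c\Tr\,(G_c^*H_c\log H_c-\log H_c)+\la J_*,(\mathbf H\log\mathbf H)J_*\ra .
\]
The inequality $t\log t\geq\log t$ bounds the last term from below by
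\[
\la J_*,(\log\mathbf H)J_*\ra=\sum_c\Tr\,(1-G_c^*)\log H_c .
\]
The total is thus at least $\sum_c\Tr G_c^*(H_c-1)\log H_c$. The spectrum of $H_c$ lies in $[\ell^{-1},\ell]$, where $(t-1)\log t\geq(t-1)^2/\ell$. Together with $G_c^*\geq\ell^{-1}$ and $|M_c-G_c^*|\leq|H_c-1|$, this gives \eqref{stab}. Applying \eqref{stab} to a second solution proves uniqueness.
\end{proof}

We can now state our main result.

\begin{theorem}
For every $D\geq3$ there is a constant $C$ with the following property. If $J$ is $(L,\eps,n)$-admissible and $\delta=\eps\,(L\log n)^C$, then
\begin{equation}\label{main}
\sum_{c=0}^D|G_c-G_c^*|^2\leq\delta\, n,\qquad
\big|\log Z(J)+\cS_J(G^*)\big|\leq\sqrt\delta\; n .
\end{equation}
\end{theorem}

The dimensions of the spaces $V_c$ do not enter, and $L$ need not be small. Some hypothesis on the middle flattenings is necessary. For instance, $J=\lambda\sum_{k=1}^ne_k^{\otimes(D+1)}$ describes $n$ independent scalar integrals, whose free energy differs from the melonic one at order $\lambda^4$.

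\section{General model, large $N$ limit}\label{sec:proof}

\subsection{Conditional covariances and a priori bounds}

Let $\mu$ be the probability measure on $x=(x_1,\dots,x_D)$ with density $e^{-|\chi|^2/2}/Z(J)$ with respect to $\gamma$. In this section $\E$ denotes the expectation under $\mu$. For $S\subset\{1,\dots,D\}$, let $J_S$ be the contraction of $J$ with the vectors $x_s$, $s\in S$. It is a random tensor carrying the remaining colors.

For $c\geq1$ we can write $\chi=B_cx_c$, where the matrix $B_c:V_c\to V_0$ is $J_{\{1,\dots,D\}\setminus\{c\}}$ and does not depend on $x_c$. We set
\begin{equation}
R_c=(1+B_c^\top B_c)^{-1},\qquad \widetilde R_c=(1+B_cB_c^\top)^{-1},\qquad \Theta_c=B_cR_c .
\end{equation}
Under $\mu$, and conditionally on the other vectors, $x_c$ is a centered Gaussian vector of covariance $R_c\leq1$. Hence, for smooth $f$ with polynomially bounded derivatives,
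\begin{equation}\label{ibp}
\E[x_{c,k}\,f]=\sum_l\E\big[(R_c)_{kl}\,\partial f/\partial x_{c,l}\big].
\end{equation}
Integrating over $x_0$ gives $G_0=1-\E\chi\chi^\top$. Since $B_cR_cB_c^\top=1-\widetilde R_c$, we obtain
\begin{equation}\label{GR}
G_c=\E R_c,\qquad G_0=\E\widetilde R_c\qquad(c\geq1).
\end{equation}

All our estimates will involve a single random variable. Let $\Xi(x)$ be the smallest number $\Xi\geq L$ such that, for every $S$, one has $|J_S|\leq\Xi\sqrt n$, all flattenings of $J_S$ have norm at most $\Xi$, and all middle flattenings of $J_S$ have norm at most $\eps\,\Xi$.

\begin{lemma}\label{lem:apriori}
One has $\E|\chi|^2\leq|J|^2$. For every integer $k\geq1$, one has $\E\,\Xi^k\leq C_{k,D}\,L^k(\log n)^{kD/2}$.
\end{lemma}

\begin{proof}
We first show that $\E f\leq\E_\gamma f$ if $f\geq0$ is convex in each $x_c$ separately. Conditionally on $x_2,\dots,x_D$, adding to $x_1$ an independent centered Gaussian vector of covariance $1-R_1$ produces a standard Gaussian vector $g$. Jensen's inequality gives $\E f\leq\E f_1$, with $f_1(x_2,\dots,x_D)=\E_gf(g,x_2,\dots,x_D)$. The function $f_1$ is again separately convex, so we can iterate. In particular $\E|\chi|^2\leq\E_\gamma|\chi|^2=|J|^2$. Powers of norms of $J_S$ are separately convex, so it suffices to bound their moments under $\gamma$.

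We use the noncommutative Khintchine inequality \cite{Buchholz}. For an integer $p\geq1$, matrices $A_k$ and independent standard Gaussian variables $g_k$, it states that the Schatten norm satisfies
\[
\E_g\Big\|\sum_kg_kA_k\Big\|_{2p}^{2p}\leq(2p)^p\Big[\Tr\Big(\sum_kA_k^\top A_k\Big)^p+\Tr\Big(\sum_kA_kA_k^\top\Big)^p\Big].
\]
The two traces are the $2p$-th powers of the Schatten norms of the matrices obtained by attaching the index $k$ to the rows or to the columns. Applying the inequality once for each color in $S$ yields
\begin{equation}\label{nck}
\E_\gamma\|J_S^P\|_{2p}^{2p}\leq(2p)^{pD}\sum_{S'\subset S}\|J^{P\cup S'}\|_{2p}^{2p}.
\end{equation}
Each term of the sum is at most $\|J^{P\cup S'}\|^{2p-2}|J|^2\leq nL^{2p}$. If $J_S^P$ is a middle flattening, so is $J^{P\cup S'}$, and the term is at most $n\eps^{-2}(\eps L)^{2p}\leq n^3(\eps L)^{2p}$. Regarding $J_S$ as a column vector, the same inequality gives $\E_\gamma|J_S|^{2p}\leq2^D(2p)^{pD}|J|^{2p}$. We take $p=k+\lceil\log n\rceil$, so that $n^{3/2p}\leq e^{3/2}$, and sum over the finitely many choices of $S$ and $P$.
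\end{proof}

From now on we write $a\prec b$ if $|a|\leq(2\Xi)^Cb$ for all $x$, and $a=O_*(b)$ if $|a|\leq(L\log n)^Cb$, with $C$ depending only on $D$. By Lemma \ref{lem:apriori}, if $b$ is deterministic, $a\prec b$ implies $\E|a|=O_*(b)$.

\subsection{Regular and slow fields}

A \emph{field} is a smooth matrix-valued function $F(x)$. Its Jacobian $\nabla F$ is the linear map $u\mapsto\partial_uF$ from $V_1\oplus\dots\oplus V_D$ to the Euclidean space of matrices. We use both its operator norm and its Euclidean norm:
\[
\|\nabla F\|=\sup_{|u|=1}|\partial_uF|,\qquad|\nabla F|^2=\sum_k|\partial_kF|^2,
\]
where $k$ runs over an orthonormal basis.

\begin{definition}
A field $F$ is \emph{regular} if $\|F\|\prec1$, $\|\nabla F\|\prec1$ and $|\nabla F|\prec\sqrt n$. It is \emph{slow} if, in addition, $|\nabla F|\prec\eps\sqrt n$.
\end{definition}

Both classes are stable under sums, products and transposition. Constant matrices of norm $\prec1$ are slow. For a symmetric field one has $|\partial_uf(F)|\leq\sup|f'|\,|\partial_uF|$, the supremum being over an interval containing the spectrum. So if $F$ is symmetric and regular (resp. slow), with spectrum in $[\ell^{-1},\ell]$, then $F^{-1}$ and $F\log F$ are regular (resp. slow). Only a bounded number of such operations will be performed, so all constants depend on $D$ alone.

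The Jacobian of $B_c$ with respect to $x_j$, $j\neq c$, is a flattening of $J_{\{1,\dots,D\}\setminus\{c,j\}}$. Hence $B_c$ is regular. Using $\partial R_c=-R_c\,\partial(B_c^\top B_c)\,R_c$ and its analogue for $\widetilde R_c$, we see that $R_c$, $\widetilde R_c$ and $\Theta_c$ are regular. We also have $|\Theta_c|\leq|B_c|\prec\sqrt n$.

Because our tensors are real, a twisted contraction will appear. To include it, we let $J'$ denote either $J$, or the tensor obtained from $J$ by exchanging the factor $V_0$ with one factor $V_c$. In the second case it is understood that $F_0$ maps $V_0$ to $V_c$, and that $F_c$ maps $V_c$ to $V_0$. We set
\[
\Phi_i'(F)=J'^{\,i}\Big(\bigotimes_{j\neq i}F_j\Big)(J^i)^\top,
\qquad\text{so that}\qquad
\Big\la J',\Big(\bigotimes_jF_j\Big)J\Big\ra=\la F_i,\Phi_i'(F)\ra .
\]

The key observation is that a melon damps the fluctuations of the matrices on its lines.

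\begin{lemma}\label{lem:slow}
If the fields $F_j$, $j\neq i$, are regular, then $\Phi_i'(F)$ is slow.
\end{lemma}

\begin{proof}
Clearly $\|\Phi_i'(F)\|\leq L^2\prod_j\|F_j\|$. For $j\neq i$, let $\mathbf F=\bigotimes_{m\neq i,j}F_m$, and let $\Psi_j$ be the linear map sending a matrix $X$ to $\Phi_i'(F)$ with $F_j$ replaced by $X$. Then
\[
\nabla\Phi_i'(F)=\sum_{j\neq i}\Psi_j\circ\nabla F_j .
\]
We bound $\Psi_j$ in two ways. First, by Cauchy--Schwarz,
\[
|\la Y,\Psi_j(X)\ra|\leq|Y^\top J'^{\,i}|\;\|\mathbf F\|\;|XJ^j|\leq L^2\|\mathbf F\|\,|Y|\,|X|,
\]
so $\|\Psi_j\|\prec1$. Second, the matrix entries of $\Psi_j$ are, up to their order, those of $J'^{\{i,j\}}\,\mathbf F\,(J^{\{i,j\}})^\top$. Since $D\geq3$, these are middle flattenings, so
\[
|\Psi_j|\leq\eps L\,\|\mathbf F\|\,|J|\prec\eps\sqrt n .
\]
We conclude with $\|\Psi_j\circ\nabla F_j\|\leq\|\Psi_j\|\,\|\nabla F_j\|$ and $|\Psi_j\circ\nabla F_j|\leq|\Psi_j|\,\|\nabla F_j\|$.
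\end{proof}

The next lemma replaces $x_sx_s^\top$ by $R_s$ on a line of a melon.

\begin{lemma}\label{lem:wick}
Let $S\subset\{1,\dots,D\}$ have at most $D-2$ elements, and contain no exchanged color. If the fields $F_j$, $j\notin S$, are regular, then
\begin{equation}
\E\Big\la J'_S,\Big(\bigotimes_{j\notin S}F_j\Big)J_S\Big\ra
=\E\Big\la J',\Big(\bigotimes_{j\notin S}F_j\otimes\bigotimes_{s\in S}R_s\Big)J\Big\ra+O_*(\eps n).
\end{equation}
\end{lemma}

\begin{proof}
We proceed by induction on the size of $S$, the case $S=\emptyset$ being trivial. Pick $s\in S$, and set $K=J_{S\setminus\{s\}}$ and $K'=J'_{S\setminus\{s\}}$. These tensors do not depend on $x_s$. Denoting by $K_k$, $K'_k$ their slices along the color $s$, we have $J_S=\sum_kx_{s,k}K_k$ and $J_S'=\sum_kx_{s,k}K_k'$. We apply \eqref{ibp} to the factor $x_{s,k}$ in $J_S'$.

When the derivative hits $J_S$, it produces
\[
\E\Big\la K',\Big(R_s\otimes\bigotimes_{j\notin S}F_j\Big)K\Big\ra .
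\]
The induction hypothesis applies to this term, because $R_s$ is regular.

When the derivative hits $F_j$, it produces the expectation of
\[
\sum_{k,l}(R_s)_{kl}\,\la\partial_{s,l}F_j,\,A_k\ra,\qquad
A_k=(K_k')^j\,\mathbf F\,(J_S^j)^\top,\qquad\mathbf F=\bigotimes_{m\notin S,\,m\neq j}F_m .
\]
The matrices $A_k$, stacked on top of each other, form the matrix $K'^{\{s,j\}}\,\mathbf F\,(J_S^j)^\top$. The tensor $K'$ has at least four colors, so $K'^{\{s,j\}}$ is a middle flattening and
\[
\Big(\sum_k|A_k|^2\Big)^{1/2}\leq\eps\,\Xi\,\|\mathbf F\|\,|J_S|\prec\eps\sqrt n .
\]
Since $\|R_s\|\leq1$ and $|\nabla F_j|\prec\sqrt n$, this term is $O_*(\eps n)$.
\end{proof}

\subsection{Dyson equations}

We define the random self-energies
\begin{equation}
\Sigma_0=\Phi_0(R_1,\dots,R_D),\qquad
\Sigma_c=\Phi_c\big(\widetilde R_c,(R_j)_{j\neq0,c}\big)\quad(c\geq1),
\end{equation}
where $\widetilde R_c$ is placed on the color $0$. They are symmetric, satisfy $0\leq\Sigma_c\leq L^2$, and are slow by Lemma \ref{lem:slow}. Therefore the fields
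\begin{equation}
M_c:=(1+\Sigma_c)^{-1},\qquad c=0,\dots,D,
\end{equation}
are slow and satisfy $\ell^{-1}\leq M_c\leq1$. We now show that slow fields cannot distinguish them from the conditional covariances.

\begin{proposition}\label{prop:dyson}
Let $c\geq1$. For every slow field $Y$, acting on $V_c$ or on $V_0$ respectively,
\begin{equation}\label{weak}
\E\Tr Y(R_c-M_c)=O_*(\eps n),\qquad\E\Tr Y(\widetilde R_c-M_0)=O_*(\eps n).
\end{equation}
\end{proposition}

\begin{proof}
We drop the index $c$ from $B,R,\widetilde R,\Theta$. Choose $j\geq1$ with $j\neq c$, and let $S=\{1,\dots,D\}\setminus\{c,j\}$, which has $D-2$ elements. Write $B=\sum_kx_{j,k}B_{(k)}$. The matrices $B_{(k)}$ are the slices of $J_S$ along the color $j$. Direct computation gives
\[
1-R=B^\top\Theta,\qquad1-\widetilde R=B\Theta^\top,\qquad
\partial_{j,l}\Theta=\widetilde RB_{(l)}R-\Theta B_{(l)}^\top\Theta .
\]
Applying \eqref{ibp} to $x_j$, we find $\E\Tr Y(1-R)=\E[I_1+I_2-I_3]$, with
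\begin{align*}
I_1&=\sum_{k,l}(R_j)_{kl}\Tr\big(\partial_{j,l}Y\,B_{(k)}^\top\Theta\big),\\
I_2&=\sum_{k,l}(R_j)_{kl}\Tr\big(YB_{(k)}^\top\widetilde RB_{(l)}R\big)
=\big\la J_S,\big(\widetilde R\otimes(RY)^\top\otimes R_j\big)J_S\big\ra,\\
I_3&=\sum_{k,l}(R_j)_{kl}\Tr\big(YB_{(k)}^\top\Theta B_{(l)}^\top\Theta\big)
=\big\la J_S',\big((\Theta Y)^\top\otimes\Theta\otimes R_j\big)J_S\big\ra .
\end{align*}
Here the three tensor factors act on the colors $0,c,j$ in this order, and $J'$ is $J$ with $V_0$ and $V_c$ exchanged.

Since $Y$ is slow, $|I_1|\leq|\nabla Y|\,|J_S|\,\|\Theta\|\prec\eps n$. By Lemma \ref{lem:wick},
\[
\E I_2=\E\Tr(Y\Sigma_cR)+O_*(\eps n),\qquad
\E I_3=\E\la(\Theta Y)^\top,U\ra+O_*(\eps n),
\]
where $U=\Phi_0'(F)$, with $F_c=\Theta$ and $F_m=R_m$ for $m\neq0,c$.

The field $U$ is slow by Lemma \ref{lem:slow}. It is odd in $x_j$, because $\Theta$ is odd and every $R_m$ is even. Its conditional mean given the other vectors therefore vanishes. The Gaussian Poincar\'e inequality, applied to $x_j$ with its covariance $R_j\leq1$, gives
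\[
\E|U|^2\leq\E|\nabla U|^2=O_*(\eps^2n).
\]
As $|\Theta Y|\prec\sqrt n$, Cauchy--Schwarz yields $\E I_3=O_*(\eps n)$. We have shown that
\[
\E\Tr Y\big(1-(1+\Sigma_c)R\big)=O_*(\eps n).
\]
Replacing $Y$ by the slow field $YM_c$ gives the first estimate.

For the second one, we integrate by parts in $\E\Tr Y(1-\widetilde R)=\E\Tr YB\Theta^\top$. The term containing $\partial Y$ is bounded as before. The other two terms are
\[
\big\la J_S,(\widetilde RY\otimes R\otimes R_j)J_S\big\ra\qquad\text{and}\qquad
-\big\la J_S',(\Theta^\top\otimes Y^\top\Theta\otimes R_j)J_S\big\ra .
\]
By Lemma \ref{lem:wick}, their expectations are $\E\Tr(Y\Sigma_0\widetilde R)$ and $-\E\la Y^\top\Theta,U'\ra$, up to $O_*(\eps n)$. Here $U'=\Phi_c'(F)$, with $F_0=\Theta^\top$ and $F_m=R_m$ for $m\neq0,c$. This field is slow and odd in $x_j$, so its contribution is $O_*(\eps n)$. It remains to replace $Y$ by $YM_0$.
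\end{proof}

\begin{proposition}\label{prop:close}
For every color $c$ and every regular field $W$ acting on $V_c$,
\begin{equation}\label{closed}
\E\big\la W,\,1+\Phi_c(M)-M_c^{-1}\big\ra=O_*(\eps n).
\end{equation}
Consequently,
\begin{equation}\label{L2}
\E\sum_c|M_c-G_c^*|^2=O_*(\eps n).
\end{equation}
\end{proposition}

\begin{proof}
The left-hand side of \eqref{closed} is $\E\la W,\Phi_c(M)-\Sigma_c\ra$. We pass from $\Sigma_c$ to $\Phi_c(M)$ by changing one argument at a time. The step at color $j\geq1$ contributes $\E\la M_j-R_j,Y_j\ra$. If $c\geq1$, there is also a step at color $0$, which contributes $\E\la M_0-\widetilde R_c,Y_0\ra$. In each case $Y_j$ is $\Phi_j$ evaluated on regular fields: $W$ on the color $c$, and one of $R_m$, $\widetilde R_c$, $M_m$ on each remaining color $m$. So $Y_j$ is slow by Lemma \ref{lem:slow}, and Proposition \ref{prop:dyson} gives \eqref{closed}.

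The matrices $W_c$ built from the fields $M_c$ by \eqref{defW} are regular. The inequality \eqref{stab} holds for every $x$. Taking its expectation and using \eqref{closed} proves \eqref{L2}.
\end{proof}

\subsection{Two-point function and free energy}

\begin{proof}[Proof of the Theorem]
Let $c\geq1$. The constant matrix $Y=G_c-G_c^*$ has operator norm at most $1$, so it is slow. By \eqref{GR}, \eqref{weak} and \eqref{L2},
\[
|Y|^2=\E\la Y,R_c-M_c\ra+\E\la Y,M_c-G_c^*\ra\leq O_*(\eps n)+|Y|\,O_*(\sqrt{\eps n}).
\]
Hence $|Y|^2=O_*(\eps n)$. The same argument with $\widetilde R_1$ treats $c=0$. This proves the first bound in \eqref{main}.

We next compute the mean interaction. We use successively \eqref{GR}, then \eqref{weak} with $Y=1$, then the identity $1-M_0=M_0\Sigma_0$, and finally \eqref{closed} with $W=M_0$:
\[
\E|\chi|^2=\E\Tr(1-\widetilde R_1)=\E\la M_0,\Sigma_0\ra+O_*(\eps n)=\E\,\cE(M)+O_*(\eps n).
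\]
Changing one argument at a time gives $|\cE(M)-\cE(G^*)|\leq L^2\sqrt n\sum_c|M_c-G_c^*|$. By \eqref{L2},
\begin{equation}\label{energy}
\E|\chi|^2-\cE(G^*)=O_*(\sqrt\eps\,n).
\end{equation}

For $t\in(0,1]$ the tensor $tJ$ is admissible with the same parameters. Let $a(t)$ and $b(t)$ be the values of $\E|\chi|^2$ and $\cE(G^*)$ for this tensor. Then
\[
t\,\frac{d}{dt}\log Z(tJ)=-a(t),\qquad t\,\frac{d}{dt}\min\cS_{tJ}=b(t).
\]
The second identity holds because $\cS_{tJ}$ is affine in $t^2$, and its minimizer is unique and stays in a compact set. Both $\log Z(tJ)$ and $\min\cS_{tJ}$ vanish at $t=0$, so
\[
\log Z(J)+\cS_J(G^*)=\int_0^1\big(b(t)-a(t)\big)\frac{dt}{t}.
\]
By Lemma \ref{lem:apriori} and $G_c^*\leq1$, both $a(t)$ and $b(t)$ lie in $[0,t^2L^2n]$. The range $t\leq\eps$ thus contributes at most $\eps^2L^2n$. On the range $t\geq\eps$ we use \eqref{energy} and $\log(1/\eps)\leq\log n$. This proves the second bound in \eqref{main}.
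\end{proof}

\section{Simplicial models at arbitrary coupling}\label{sec:app}

\subsection{The colored $O(N)$ model}

We attach an index ranging from $1$ to $N\geq2$ to each edge of the complete graph on the colors $0,\dots,D$. The tensor $T^c\in V_c=(\mathbb{R}^N)^{\otimes D}$ carries the indices of the edges incident to $c$, and the simplicial vertex is
\begin{equation}
J_N(T^0,\dots,T^D)=N^{-D(D-1)/4}\sum_{\text{indices}}T^0\,T^1\cdots T^D .
\end{equation}
The model has one $O(N)$ symmetry per edge, and $Z(\lambda J_N)$ is \eqref{Z3} when $D=3$. By invariance, the two-point functions of $\lambda J_N$ equal $G_N(\lambda)$ times the identity, for a scalar $G_N(\lambda)$.

\begin{corollary}\label{cor:ON}
Let $D\geq3$ and $\lambda\in\mathbb{R}$. Let $G$ be the positive solution of $G=1-\lambda^2G^{D+1}$, and set
\begin{equation}\label{F}
F(\lambda)=\frac{D+1}{2}\log G+\frac D2(1-G).
\end{equation}
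Then, with $C$ depending only on $D$,
\begin{equation}\label{rate}
|G_N(\lambda)-G|+\Big|\frac{\log Z(\lambda J_N)}{N^D}-F(\lambda)\Big|
\leq\frac{\big((2+|\lambda|)\log N\big)^C}{N^{(D-2)/4}} .
\end{equation}
\end{corollary}

\begin{proof}
Consider a flattening with $p$ colors on one side. An edge across the cut contributes an identity matrix, and an edge within one side contributes a vector of norm $\sqrt N$. The number of edges of the second kind is
\begin{equation}\label{count}
\binom p2+\binom{D+1-p}{2}=\frac{D(D-1)}{2}-(p-1)(D-p).
\end{equation}
Hence $\|J_N^P\|=N^{-(p-1)(D-p)/2}$, and $J_N^c(J_N^c)^\top=1$. It follows that $\lambda J_N$ is admissible with
\[
L=\max(1,|\lambda|),\qquad\eps=N^{-(D-2)/2},\qquad n=N^D .
\]
The scalar matrices $G_c^*=G$ solve \eqref{SD}, and $\cS_{\lambda J_N}(G^*)=-N^DF(\lambda)$. The Theorem gives \eqref{rate}.
\end{proof}

The limit is the analytic continuation to all $g=-\lambda^2<0$ of the melonic series of \cite{BGRR,CT}, whose radius of convergence is $D^D/(D+1)^{D+1}$. The bound \eqref{rate} even allows $\lambda$ to grow as a small power of $N$. This reaches the strong coupling regime $G\sim|\lambda|^{-2/(D+1)}$.

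\subsection{Field theories and quantum mechanics}

Spacetime and flavor indices can be included by taking $J=J_N\otimes K$, where $K$ lies in a Hilbert tensor product $W_0\otimes\dots\otimes W_D$ of real separable spaces. In finite dimension we write $\cS^*(K)=\min\cS_K$. Since minimizers are bounded by $1$,
\[
|\cS^*(K)-\cS^*(K')|\leq\tfrac12\,|K-K'|\,(|K|+|K'|).
\]
So $\cS^*$ extends by continuity to infinite dimension. In that case $J(x_0,\dots,x_D)$ is defined as the $L^2(\gamma)$ limit of its finite-dimensional truncations.

\begin{corollary}\label{cor:K}
For every such $K$,
\begin{equation}
\lim_{N\to\infty}N^{-D}\log Z(J_N\otimes K)=-\cS^*(K).
\end{equation}
If the spaces $W_c$ are finite-dimensional, the two-point functions have the form $1\otimes g_c(N)$, and $g(N)$ converges to the solution of \eqref{SD} for $K$.
\end{corollary}

\begin{proof}
Norms of flattenings are multiplicative, and those of $K$ are at most $|K|$. In finite dimension, $J_N\otimes K$ is therefore admissible with $L=\max(1,|K|)$, and $\eps$, $n$ as before. The solution of \eqref{SD} is the identity tensored with the solution for $K$. The form of the two-point functions follows from $O(N)$ invariance, and the Theorem applies. Its bounds do not depend on $\dim W_c$. They pass to infinite dimension because, at fixed $N$, $Z$ is positive and continuous under $L^2$ convergence of the interaction.
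\end{proof}

We give four examples, all valid for every real $\lambda$.

\begin{enumerate}
\item For $W_c=\mathbb{C}\simeq\mathbb{R}^2$ and $K=\lambda\,\mathrm{Re}(z_0\cdots z_D)$, one obtains the complex colored model of \cite{G2,BGRR}, at imaginary coupling.

\item On a finite lattice with positive definite bare propagators $C_c$, take $K(f_0,\dots,f_D)=\lambda\sum_z\prod_c(C_c^{1/2}f_c)(z)$. The full propagators converge to the unique positive definite solution of
\begin{equation}
(P_c^{-1})(z,z')=(C_c^{-1})(z,z')+\lambda^2\prod_{j\neq c}P_j(z,z').
\end{equation}

\item For massive fields on a two-dimensional torus, with propagator $C$ and the same local vertex, one has $|K|^2=\lambda^2\iint C(z,z')^{D+1}\,dz\,dz'<\infty$. The free energy of this continuum field theory is thus melonic.

\item Let $\chi_N=J_N(\,\cdot\,,T^1,\dots,T^D)$, and consider the Schr\"odinger operator
\begin{equation}
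H_\lambda=\frac12\sum_{c=1}^D\big(-\Delta_{T^c}+|T^c|^2\big)+\frac{\lambda^2}{2}\,|\chi_N|^2 .
\end{equation}
For $D=3$ this is the colored version of the prismatic quantum mechanics \cite{prism}. Take $W_c=L^2(\mathbb{R}/\beta\mathbb{Z})$, $C=(1-\partial_\tau^2)^{-1}$ and $K=\lambda\int f_0\prod_{c\geq1}(C^{1/2}f_c)\,d\tau$, so that $|K|^2=\lambda^2\beta\,C(0,0)^D<\infty$. The Feynman--Kac formula gives $\Tr e^{-\beta H_\lambda}/\Tr e^{-\beta H_0}=Z(J_N\otimes K)$. This Hamiltonian, which involves no disorder, has a melonic free energy at every temperature and every coupling.
\end{enumerate}

\subsection{Group field theories}

Let $\Gamma$ be a finite group of order $N\geq2$. In the colored Boulatov--Ooguri model \cite{Boulatov,Ooguri,colored}, $V_c$ is the space of functions on $\Gamma^D/\Gamma$, the quotient by the diagonal right action. The orbits form an orthonormal basis $(e_y)$ of $V_c$. A \emph{labeling} assigns a group element to each edge of the complete graph on the colors, up to a common right multiplication. A labeling $h$ determines an orbit $y_c(h)$ at each color, and the vertex is
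\begin{equation}
J_\Gamma=N^{-D(D-1)/4}\sum_h e_{y_0(h)}\otimes\dots\otimes e_{y_D(h)} .
\end{equation}

\begin{corollary}
For every $D\geq3$ and $\lambda\in\mathbb{R}$, and along any sequence of finite groups whose order $N$ tends to infinity, $N^{1-D}\log Z(\lambda J_\Gamma)$ converges to the function $F(\lambda)$ of \eqref{F}.
\end{corollary}

\begin{proof}
Fix the orbits at $p\geq1$ colors. Any two of these colors share an edge. So, if the orbits are compatible, they determine the elements on all edges incident to these colors, up to a common factor. The number of labelings with these orbits is thus either $0$ or $N^{\binom{D+1-p}{2}}$.

The norm of a matrix with non-negative entries is at most the geometric mean of its largest row sum and its largest column sum. With \eqref{count}, this gives $\|J_\Gamma^P\|\leq N^{-(p-1)(D-p)/2}$.

Every orbit at a single color extends to a labeling, and the orbits at the other $D$ colors determine that labeling. Hence $J_\Gamma^c(J_\Gamma^c)^\top=1$. We conclude as in Corollary \ref{cor:ON}, with $n=N^{D-1}$.
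\end{proof}

\subsection{Large deviations}

Control of all couplings also gives a statement about Gaussian tensors alone. Let $T^1,\dots,T^D$ be independent standard Gaussian tensors, and set $X_N=N^{-D}|\chi_N|^2$. This variable has mean $1$. For $D=3$ it is the normalized prism invariant.

\begin{corollary}
For every $0<s<1$,
\begin{equation}
\lim_{N\to\infty}\frac{1}{N^D}\log\mathbb{P}(X_N\leq s)=\frac12\log s+\frac{D+1}{2}\big(1-s^{1/(D+1)}\big).
\end{equation}
\end{corollary}

\begin{proof}
By Corollary \ref{cor:ON}, $N^{-D}\log\E_\gamma e^{-uN^DX_N/2}$ converges to $f(u)=F(\sqrt u)$ for all $u\geq0$. The function $f$ is differentiable, and $s(u):=-2f'(u)=G^{D+1}$ decreases continuously from $1$ to $0$.

Chebyshev's inequality, with $u$ chosen so that $s(u)=s$, gives the upper bound $f(u)+us/2$. This is the announced value.

Since $f$ is differentiable, $X_N$ converges in probability to $s(u)$ under the measure tilted by $e^{-uN^DX_N/2}$, for each $u>0$. Choosing $s(u)=s-\eta$ with $\eta>0$ small gives the lower bound $f(u)+u(s-2\eta)/2$. It remains to let $\eta\to0$.
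\end{proof}

\section{Conclusion}

We have shown that colored simplicial tensor models with an imaginary coupling have a large $N$ limit as integrals, in every rank $D\geq3$, and that this limit is melonic at every coupling. In particular, they have no large $N$ phase transition along the imaginary axis. The only properties of the vertex that matter are its multilinearity and the norms of its flattenings. For this reason the same theorem covers tensor models, tensor field theories, bosonic tensor quantum mechanics and group field theories.

\medskip

Several questions are not settled here. At real coupling the integral diverges, so the critical point of \cite{BGRR,CT} is reached only by analytic continuation of our limit. The single-tensor models of \cite{CT,prism} are not covered, because their interaction is not multilinear in independent fields. The fermionic models of \cite{Witten,KT} are not covered either, because our estimates use a positive measure. Finally, the rate in \eqref{rate} is not expected to be optimal, and we have not proved Borel summability. Since the error terms of section \ref{sec:proof} are explicit, a natural next step is to iterate the integration by parts and obtain the subleading orders in $1/N$ at arbitrary coupling.

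\end{document}
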